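\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\FF}{\mathbb{F}}\newcommand{\PP}{\mathbb{P}}\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\FT}{FT}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rk}{rank}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak}

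\title{$R$-equivalence on Del Pezzo Surfaces of Degree Two:\\ Finite Fields of Odd Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a del Pezzo surface over a finite field $k$. Swinnerton-Dyer (1981) showed that $X(k)$ is a single $R$-equivalence class when $X$ is a cubic surface, and Koll\'ar and Szab\'o (2003) showed this in every degree when $k$ is large enough. We prove it in degree two for every finite field of odd characteristic. The same then holds over local fields of odd residue characteristic, for surfaces with good reduction.

The curves come from a result on elliptic surfaces of arbitrary height. For example, if an elliptic surface over $\PP^1_k$ has singular fibres and these are irreducible and nodal, then each $k$-point of order prime to the characteristic on a smooth fibre is joined to the zero section by a rational curve defined over $k$ itself. We obtain these curves as traces of Heegner points from extensions of $k$.
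\end{abstract}

\section{Introduction}

Let $X$ be a projective variety over a field $k$. \textit{$R$-equivalence}, written $\sim$, is the equivalence relation on $X(k)$ generated by $r(0)\sim r(\infty)$ for all $k$-morphisms $r:\PP^1\to X$. It is \textit{trivial} if it has exactly one class. For a smooth separably rationally connected variety over a finite field, it is trivial once $\#k$ exceeds a bound depending on the dimension and degree \cite{KS}. Whether any bound is needed is an open problem; see \cite{CT} for a survey of such questions. The answer also determines $R$-equivalence over local fields at the places of good reduction \cite{Kol04}.

Small fields are difficult because the argument of \cite{KS} finds points on a space of rational curves by the Lang--Weil estimates. On cubic surfaces, chords and tangents provide a substitute \cite{SD}. A del Pezzo surface of degree two, which in odd characteristic is a double plane branched along a smooth quartic, has no such composition law. It is unirational over a finite field \cite{STV,FvL}, but a unirational parametrization can miss rational points.

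We settle the problem for these surfaces in odd characteristic. We view a rational curve as a point of an elliptic curve over a rational function field, and produce such points from simple zeros of $L$-functions. A large field is still needed to choose the $L$-function. However, the resulting point is defined over a constant extension of a rational function field over $k$, so its trace is a rational curve over $k$.

\subsection{Main Results}

Throughout, $k=\FF_q$ has odd characteristic $p$, and $k_n=\FF_{q^n}$. In Section~\ref{sec:A} we prove:

\begin{maintheorem}\label{A}
$R$-equivalence is trivial on every del Pezzo surface of degree two over $k$.
\end{maintheorem}

\begin{corollary}
Let $X$ be a del Pezzo surface of degree two over a non-archimedean local field of odd residue characteristic. If $X$ has a smooth proper model whose special fibre is a del Pezzo surface, then $R$-equivalence on $X$ is trivial.
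\end{corollary}
\begin{proof}
The special fibre is separably rationally connected, so specialization is a bijection on $R$-equivalence classes \cite[Thm.~2]{Kol04}.
\end{proof}

Let $E$ be an elliptic curve over $k(t)$. An \textit{odd place} of $E$ is one where the conductor exponent is odd, such as a place of multiplicative reduction. For a prime $\ell\ne p$, we call $E$ \textit{$\ell$-irreducible} if $E[\ell]$ is an absolutely irreducible representation of the Galois group of $\bar k(t)$. Theorem~\ref{A} rests on the following result, proved in Section~\ref{sec:B}.

\begin{maintheorem}\label{B}
Let $E/k(t)$ have an odd place, and good reduction $E_0$, $E_\infty$ at $t=0,\infty$. Let $P\in E_0(k)$ have order prime to $p$, and suppose that $E$ is $\ell$-irreducible for every prime $\ell$ dividing this order. Then there are a nonconstant $f\in k[w]$ with $f(0)=0$ and a point $\sigma\in(f^*E)(k(w))$ such that $\sigma(0)=P$ and $\sigma(\infty)=O$.
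\end{maintheorem}

\begin{corollary}\label{nodalcor}
Let $Y\to\PP^1_k$ be an elliptic surface with a section and at least one singular fibre, and suppose that all singular fibres have type $\mathrm I_1$. Then every $k$-point of order prime to $p$ on a smooth fibre is joined to the origin of that fibre by a $k$-morphism $\PP^1\to Y$.
\end{corollary}
\begin{proof}
Place the fibre at $t=0$. The generic fibre is $\ell$-irreducible for all $\ell\neq p$ by Lemma~\ref{nodal}. The base change $t=u^2/(u^3+1)$ preserves this, since it has prime degree and ramifies over a good place. It sends both $0$ and $\infty$ to $0$, so Theorem~\ref{B} applies.
\end{proof}

This covers K3 surfaces and surfaces of Kodaira dimension one. By contrast, a very general complex elliptic surface of height at least three acquires no section under any rational base change \cite{Ulm17}. Our method does not reach points of order divisible by $p$. In degree two we avoid them by using the Geiser involution. Degree one and characteristic two are left open.

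\subsection{Timeline of Prior Work}

\begin{itemize}
\item \textbf{1972, 1981:} Manin \cite{Man} introduces $R$-equivalence. Swinnerton-Dyer \cite{SD} proves that it is trivial on smooth cubic surfaces over all finite fields.
\item \textbf{2002, 2005:} Katz \cite{Kat02} and Ulmer \cite{Ulm05} use monodromy to find twists whose $L$-functions vanish to the least possible order. We use this method, and keep track of the value of the resulting point at one fibre.
\item \textbf{2003, 2004:} Koll\'ar and Szab\'o \cite{KS} treat large finite fields, and Koll\'ar \cite{Kol04} proves the specialization theorem.
\item \textbf{2005:} Bogomolov and Tschinkel \cite{BT} find rational curves through the points of Kummer surfaces over $\bar\FF_p$, allowing extensions of the field of definition.
\item \textbf{2014, 2016:} Salgado, Testa and V\'arilly-Alvarado \cite{STV} and Festi and van Luijk \cite{FvL} prove unirationality in degree two over all finite fields.
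\item \textbf{2016:} Pries and Ulmer \cite{PU} obtain large analytic ranks in Artin--Schreier towers of rational function fields. We work in these towers.
\item \textbf{2024:} Boughattas \cite{Bou} proves that $R$-equivalence is trivial on conic bundles over finite fields of odd characteristic, under restrictions on the non-split fibres.
\end{itemize}

\section{Background}

\subsection{Properties of $R$-equivalence on Surfaces}

\begin{fact}\label{bir}
A birational morphism of smooth projective surfaces induces a bijection on $R$-equivalence classes. A rational map from a smooth projective surface to a projective variety sends $R$-equivalent points of its domain to $R$-equivalent points.
\end{fact}
\noindent The first statement is checked on the blow-up of a closed point. The second follows by resolving indeterminacies.

\begin{theorem}\label{known}
Let $X$ be a del Pezzo surface over $k$.
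\begin{enumerate}
\item[(a)] $\#X(k)\equiv1\pmod q$ \textup{(Weil; see \cite[\S27]{Man})}.
\item[(b)] If $X$ has degree three, $R$-equivalence on $X$ is trivial \textup{\cite{SD}}.
\item[(c)] If $X$ has degree two, it is unirational over $k$ \textup{\cite{STV,FvL}}.
\end{enumerate}
\end{theorem}

\subsection{Results on Elliptic Curves over Function Fields}

\begin{fact}[\cite{Shi}]\label{narrow}
On a relatively minimal elliptic surface with a section and a singular fibre, the sections that meet the identity component of every fibre form a torsion-free group.
\end{fact}

\begin{lemma}\label{nodal}
The generic fibre of a surface as in Corollary~\ref{nodalcor} is $\ell$-irreducible for all $\ell\ne p$.
\end{lemma}
\begin{proof}
The geometric monodromy group of $E[\ell]$ is generated by inertia groups, each generated by a transvection. The only stable line of a transvection is its fixed line. A stable line would therefore give a section of order $\ell$ over $\bar k$, against Fact~\ref{narrow}.
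\end{proof}

\begin{theorem}[Qiu]\label{GZ}
Let $F$ be a global function field and $E/F$ an elliptic curve whose Tate module is geometrically absolutely irreducible. Let $K/F$ be a separable quadratic extension, and $\Omega$ a finite order Hecke character of $K$ that is trivial on the ideles of $F$. If $L(E/K,\Omega,s)$ has a simple zero at $s=1$, then the $\Omega$-component of $E(K^{\mathrm{ab}})\otimes\mathbb C$ is nonzero.
\end{theorem}
\noindent This is the Gross--Zagier--Zhang formula \cite[Thm.~1.2.1]{Qiu}, applied with the quaternion algebra and test vectors given by the Tunnell--Saito theorem. For isotrivial $E$ it also follows from \cite{Mil}.

\subsection{The Fourier Transform}

We take coefficients in a finite extension of $\FF_\ell$ or $\Q_\ell$ containing $\mu_p$, and fix a nontrivial character $\psi$ of $\FF_p$. Write $\cL_c$ for the Artin--Schreier sheaf of $x\mapsto\psi(\Tr cx)$, on either of two dual affine lines. The Fourier transform $\FT(K)$ has stalks $R\Gamma_c(\A^1_{\bar k},K\otimes\cL_a)$. We suppress shifts.

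\begin{theorem}[\cite{Lau}, {\cite[Ch.~8]{Kat88}}]\label{FT}
\mbox{}
\begin{enumerate}
\item[(a)] $\FT$ is an exact autoequivalence of the perverse sheaves on $\A^1_{\bar k}$, and commutes with duality up to $x\mapsto-x$. It sends the skyscraper at $c$ to $\cL_c$, and constant sheaves to sheaves supported at $0$.
\item[(b)] Suppose the coefficients have characteristic zero. Let $\cA$ be an irreducible middle extension of rank two, unramified at $\infty$. Then $\FT(\cA)$ is lisse on $\Gm$ and tame at $0$, where a generator $u$ of inertia satisfies $(u-1)^2=0$. At $\infty$ it decomposes as $\bigoplus_{z\in\bar k}\cL_z\otimes M_z$. Here $M_z$ has slopes $<1$, and its rank is the conductor exponent of $\cA$ at $z$.
\end{enumerate}
\end{theorem}
\noindent By (a), on perverse sheaves with no constant constituent, the functor $K\mapsto\FT(K)|_{\Gm}$ is fully faithful and induces bijections on subobjects.

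\subsection{Results on Linear Groups}

The next theorem depends on the classification of finite simple groups.

\begin{theorem}[{\cite[Thm.~7.1]{GS}}]\label{GS}
Let $d>10$, and let $\Gamma\subset\mathrm{GL}_d(\bar\FF_\ell)$ be a finite group with an irreducible quasi-simple normal subgroup $M$. Suppose a non-scalar element of $\Gamma$ has an eigenspace of codimension at most two. Then $M$ is a classical group in a natural representation, or an alternating group on its fully deleted permutation module.
\end{theorem}

\begin{proposition}\label{groups}
Let $d>16$. Let $\Gamma$ be a finite subgroup of $\mathrm{GL}_d(\bar\FF_\ell)$ or a Zariski closed subgroup of $\mathrm{GL}_d(\bar\Q_\ell)$. Suppose that $\Gamma$ is irreducible, primitive, tensor-indecomposable and self-dual, and contains $u$ with $(u-1)^2=0$ and $\rk(u-1)=2$. In the first case, $\Gamma$ has no quotient of odd prime order. In the second, $\Gamma^0$ is $\mathrm{SO}_d$ or $\mathrm{Sp}_d$.
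\end{proposition}
\begin{proof}
The scalars in $\Gamma$ lie in $\{\pm1\}$. By Clifford theory, every non-scalar normal subgroup is irreducible. In the first case let $M$ be the preimage of a minimal normal subgroup of $\Gamma$ modulo scalars. In the second let $M$ be a minimal nontrivial connected closed normal subgroup, which exists since $u\in\Gamma^0$. Some commutator $g=[u,h]$ with $h\in M$ is nontrivial. It fixes a subspace of codimension at most $4$, so it is not scalar.

If $M$ is abelian modulo scalars, then $g$ is conjugate to a nontrivial multiple of itself, so its fixed space has codimension at least $d/2>4$. Hence $M$ modulo scalars is a product of $t$ conjugate simple groups, and the module is a tensor product of $t$ factors of equal dimension. If $t\geq 2$, the fixed space of $g$ has codimension at least $\sqrt d>4$. So $t=1$.

In the first case, Theorem~\ref{GS} and self-duality show that $[M,M]$ is symplectic, orthogonal or alternating. It is perfect, and its outer automorphisms that preserve the module form a $2$-group. This gives the claim. In the second case $M=\Gamma^0$. An $\mathfrak{sl}_2$ containing $\log u$ has Dynkin index $2$ in $\mathfrak{sl}_d$, so the representation of $M$ has index at most $2$. By \cite{Dyn}, the only irreducible representations of index at most $2$ and dimension above $8$ are the natural ones of $\mathrm{SL}$, $\mathrm{Sp}$ and $\mathrm{SO}$, up to duality. Self-duality excludes $\mathrm{SL}$.
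\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

In this section we assume Theorem~\ref{B}. Let $\pi:X\to\PP^2$ be the double cover, $C$ its branch quartic and $\iota$ the Geiser involution. For a line $L$ put $E_L=\pi^{-1}(L)$. This curve is singular exactly over the points where $L$ is tangent to $C$. Geometrically, it is either integral or a union of two exceptional curves, and the second case occurs for finitely many $L$. Let $D\subset\PP^{2*}$ be the dual curve of $C$.

Let $\cS$ be the set of points $r(0)$, for nonconstant $k$-morphisms $r:\PP^1\to X$. It is a union of $R$-equivalence classes, and is nonempty by Theorem~\ref{known}(c).

\begin{lemma}\label{pencil}
The curve $D$ has geometric genus three. The Jacobian of a general pencil of curves $E_L$ has an odd place and is $\ell$-irreducible for all $\ell\ne p$.
\end{lemma}
\begin{proof}
There are finitely many bitangents, so the Gauss map $C\to D$ is generically injective, hence purely inseparable (possibly of degree one). This gives the genus. The degree of this map times $\deg D$ is $12$. So either $\deg D=12$, or $p=3$ and $\deg D=4$.

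A general pencil defines a rational elliptic surface with $\deg D$ singular fibres, all irreducible and of the same type. Its discriminant has degree $12$. If $\deg D=12$, the fibres have type $\mathrm I_1$ and Lemma~\ref{nodal} applies. If $\deg D=4$, they have type $\mathrm{II}$. In characteristic $3$ the discriminant of $y^2=x^3+a_2x^2+a_4x+a_6$ is $a_2^2a_4^2-a_4^3-a_2^3a_6$. It vanishes to order at least $3$ at each of the four fibres, hence to order exactly $3$. By Ogg's formula the conductor exponent is $3$, so $E[\ell]$ has Swan conductor $1$. A reducible representation with unramified determinant would have even Swan conductor.
\end{proof}

\begin{lemma}\label{move}
Let $L$ be a $k$-line with $E_L$ smooth, and let $P,Q\in E_L(k)$ with $P\in\cS$. If $Q-P$ has order $n$ prime to $p$ in $\mathrm{Pic}^0(E_L)$, then $P\sim Q$.
\end{lemma}
\begin{proof}
Choose $r:\PP^1\to X$ birational onto its image, with $r(0)=P$, and put $\varphi=\pi\circ r$. Since $p$ is odd, $d\varphi\ne0$. The surface
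\[
\Sigma=\{(t,M)\in\PP^1\times\PP^{2*}:\varphi(t)\in M\}
\]
is rational over $k$. The curves $E_M$, with origin $r(t)$, define an elliptic curve $\mathbf E$ over $k(\Sigma)$. It is the pullback of the Jacobian $J$ of the generic $E_M$.

\step{Step 1: Monodromy over $\Sigma$}
The lines $M$ for which $\varphi^*M$ is not reduced lie on finitely many rational curves in $\PP^{2*}$. So $\Sigma\to\PP^{2*}$ is \'etale over the generic point of $D$. The field $\bar k(\PP^{2*})(J[n])$ is unramified away from $D$. Its intersection with $\bar k(\Sigma)$ is thus unramified in codimension one, and is trivial by purity. Hence $\mathbf E[n]$ and $J[n]$ have the same geometric monodromy. By Lemma~\ref{pencil}, it is absolutely irreducible modulo each prime $\ell\mid n$.

\step{Step 2: Choosing a Curve in $\Sigma$}
Hilbert's irreducibility theorem over $k(u)$ is compatible with approximation at finitely many places \cite[Lem.~3.4]{Gey}. So we can choose a point of $\Sigma(k(u))$, with corresponding elliptic curve $E/k(u)$, as follows.
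\begin{itemize}
\item It reduces to $(0,L)$ at $u=0$ and at $u=\infty$.
\item $E$ has odd conductor exponent at one further place. Indeed, the germ of a general pencil at a singular member lifts to $\Sigma$ over a finite extension of $k$, by \'etaleness. We approximate this germ at a place with that residue field, and use that the conductor is locally constant.
\item It preserves the Galois group of $k_m(\Sigma)(\mathbf E[n])$ over $k(\Sigma)$, where $m=\#\mathrm{GL}_2(\Z/n)$.
\end{itemize}
The constants of both $n$-division fields lie in $k_m$. So the last condition gives $E[n]$ the same geometric monodromy as $\mathbf E[n]$. Theorem~\ref{B}, applied to the point $Q$ of $E_0=(E_L,P)$, now yields a morphism $\PP^1\to X$ sending $0$ to $Q$ and $\infty$ to $P$.
\end{proof}

If $X$ has an exceptional curve defined over $k$, it is the blow-up of a smooth cubic surface. Theorem~\ref{A} then follows from Fact~\ref{bir} and Theorem~\ref{known}(b). We assume from now on that there is no such curve. A singular $E_L$ with a smooth $k$-point is then geometrically integral, and its smooth $k$-points are $R$-equivalent.

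\begin{lemma}\label{geiser}
If $Q\in\cS$, then $Q\sim\iota Q$.
\end{lemma}
\begin{proof}
Suppose $Q\neq\iota Q$. Summing over the $q+1$ lines through $\pi(Q)$ gives
\[
\sum_L\#E_L(k)=\#X(k)+2q\equiv1\pmod p.
\]
Choose $L$ with $p\nmid\#E_L(k)$. If $E_L$ is smooth, apply Lemma~\ref{move}. Otherwise $Q$ and $\iota Q$ are smooth points of a singular $E_L$.
\end{proof}

\begin{lemma}\label{smooth}
If $E_L$ is smooth and contains a point $P\in\cS$, then every $Q\in E_L(k)$ is $R$-equivalent to $P$.
\end{lemma}
\begin{proof}
Fix an origin on $E_L$, so that $\iota x=h-x$ for some $h$. Choose an integer $j$ with $2j\equiv1$ modulo the $p$-part of $\#E_L(k)$. We claim that each $Q\in E_L(k)$ is $R$-equivalent to a point $Q^*$ with the same $p$-primary component as $jh$. If $\iota Q-Q$ has order prime to $p$, take $Q^*=Q$.

Otherwise, blow up $Q$ and $\iota Q$. This gives an elliptic surface $Y$, fibred over the lines through $\pi(Q)$, whose exceptional curves $S_0$ and $S_1$ are sections. Take $S_0$ as zero. Every fibre has at most two components, so by Fact~\ref{narrow} a torsion section has order at most two. The value of $S_1$ at $L$ has order divisible by $p$, so $S_1$ has infinite order. The section $\#E_L(k)\cdot S_1$ is therefore not contracted in $X$, and it meets $S_0$ over $L$. Thus $Q\in\cS$, and $Q\sim\iota Q$ by Lemma~\ref{geiser}. Applying Fact~\ref{bir} to multiplication by $j$ on $Y$ gives $Q\sim Q+j(\iota Q-Q)$. This proves the claim.

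Now $P^*\in\cS$, and $Q^*-P^*$ has order prime to $p$. Lemma~\ref{move} gives $P^*\sim Q^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose there is more than one class. Take any $P\in\cS$ and $Q\not\sim P$. By Lemmas~\ref{geiser} and~\ref{smooth}, $\pi(P)$ and $\pi(Q)$ span a line $L$ with $E_L$ singular. There are two possibilities.
\begin{itemize}
\item[($\alpha$)] $E_L$ is geometrically integral with a non-split node, and the node is $P$ or $Q$. Its $q+1\geq4$ smooth $k$-points are $R$-equivalent, and at most two of them are fixed by $\iota$.
\item[($\beta$)] $E_L$ consists of two conjugate curves meeting at $P$ and $Q$.
\end{itemize}

If ($\alpha$) never occurs, then $Q$ is determined by $P$ as the second point of contact of the tangent line at $\pi(P)$. Likewise $P$ is determined by $Q$. So $\#X(k)=2$, contradicting Theorem~\ref{known}(a).

Otherwise some $A\in\cS$ is not fixed by $\iota$. Let $\cC$ be its class. Taking $P=A$ shows that every $Q\notin\cC$ is the node of a curve $E_{L(Q)}$ of type ($\alpha$), where $L(Q)$ is the tangent line at $\pi(Q)$. In particular, $\cC$ contains every point not fixed by $\iota$. It therefore contains the smooth $k$-points of every curve of type ($\alpha$).

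It follows that for all $P\in\cC$ and $Q\notin\cC$, the point $Q$ is singular on the corresponding $E_L$, so that $L=L(Q)$. Hence $\cC\subset E_{L(Q)}$. Since $\#\cC\geq 4$, this determines $L(Q)$, and so $Q$ is unique. Thus $\#X(k)=\#E_{L(Q)}(k)=q+2$, again contradicting Theorem~\ref{known}(a).
\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec:B}

We will deduce the theorem from the following statement.

\begin{proposition}\label{key}
Let $E/k(t)$ be $\ell$-irreducible, with an odd place and with good reduction at $0$ and $\infty$. Let $\chi:E_0(k)\to\FF_\ell$ be a nonzero homomorphism. Then there is a nonconstant $f\in k[w]$ with $f(0)=0$ such that $f^*E$ has an odd place and a point $\sigma$ over $k(w)$ with $\sigma(\infty)=O$ and $\chi(\sigma(0))\ne0$.
\end{proposition}

The proof has three parts. We first arrange that a family of Artin--Schreier twists has root number $-1$. We then compute its monodromy, together with that of an extension which records the value at $E_0$. Finally we choose one twist and take the trace of a point on it.

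A polynomial is totally ramified at $\infty$, where $E[\ell]$ is unramified. So pullback by a nonconstant polynomial preserves $\ell$-irreducibility.

\subsection{Choosing the Base Change}

For a monic $F\in k[t]$ with $F(0)\ne0$, let $s(F)=\pm1$ be the quadratic character of the product of its roots. This is multiplicative in $F$. Let $N\in k[t]$ be the monic polynomial defining the conductor of $E$.

\begin{lemma}\label{sign}
After pullback by a nonconstant polynomial vanishing at $0$, we may assume $s(N)=-1$.
\end{lemma}
\begin{proof}
Suppose $s(N)=1$, and let $b$ be a place with odd exponent $n$. We first find a totally ramified extension $K'/k(t)_b$, of some degree $e$, over which the exponent $n'$ satisfies $n'\not\equiv en\pmod2$. If $n=1$, take $e=2$, so that $n'=1$. If $n\geq3$, the reduction is wild, so $p=3$ and the reduction is potentially good. A point of order two then generates a totally ramified cubic extension. Over it, wild inertia acts trivially on $E[2]$ and hence on $T_2E$. So $n'\in\{0,2\}$, while $en$ is odd.

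Let $v\in k[u]$ be the minimal polynomial of a generator of $k(b)^\times$, so that $s(v)=-1$. Identify the $k$-algebra $K'$ with $k(u)_v$. For large $c$, every $g\in k[u]$ with $g\equiv t\pmod{v^c}$ has ramification index $e$ at $v$, and $g^*E$ has exponent $n'$ there. Choose such a $g_0$ with $g_0\equiv u\pmod{u^2}$, and put
\[
g=g_0+(uv^ch)^p .
\]
Then $g'=g_0'\neq0$. By the Chinese remainder theorem, we can choose $h$ so that $g$ is monic of odd degree and vanishes at every zero of $g_0'$ away from $v$. Then $v$ is the only point over a bad place at which $g$ ramifies. The conductor of $g^*E$ is $N(g)\,v^{n'-en}$, and $s(N(g))=s(N)$. So the sign has changed.
\end{proof}

Assume from now on that $s(N)=-1$. For $m>8$ with $m\equiv p\pmod{p(p-1)}$, put
\[
G(z)=z^{2m}-z^2,\qquad E'=G^*E .
\]
Then $G'=-2z$, and $G$ vanishes on $\FF_p$. So $G$ is \'etale over the bad places, $E'$ has good reduction on $\FF_p\cup\{\infty\}$, and its fibre at $z=1$ is $E_0$. Let $S\subset\bar k$ denote either the set of bad points of $E'$ or the set of points where $E'[\ell]$ is ramified.

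\begin{lemma}\label{cosets}
We can choose $m$ so that, in both cases, $\#S>16$, the set $S$ is not stable under a nonzero translation, and $S$ is not a union of one or two cosets of additive subgroups of $\bar k$.
\end{lemma}
\begin{proof}
We have $S=G^{-1}(S_0)$ for the corresponding set $S_0$ of $E$, which is nonempty by $\ell$-irreducibility. Let $N_0=\prod_{b\in S_0}(t-b)$. A translation preserving $S$ preserves the separable polynomial $N_0(G)$, and so it preserves the derivative $-2zN_0'(G)$. This has degree $\equiv1\pmod p$, so the translation is zero.

A union of one or two cosets has size $p^i$, $p^i+p^j$ or $p^i+p^j-p^h$. These integers have density zero, while $\#S=2m\,\#S_0$ runs through an arithmetic progression.
\end{proof}

\subsection{The Family of Twists}

Let $\Lambda=\Z_\ell[\mu_p]\subset\bar\Q_\ell$. It has uniformizer $\ell$. Write $\FF$ for its residue field, and a bar for reduction modulo $\ell$. Let $j:U\hookrightarrow\A^1_k$ be the locus of good reduction of $E'$, and let $\cF=T_\ell E'\otimes\Lambda$ on $U$.

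For $a\ne0$, the sheaf $\cF\otimes\cL_a$ is totally wild at $\infty$ with Swan conductor $2$, and so is its reduction. Hence $\cW=\FT(Rj_*\cF)|_{\Gm}$ is a lisse sheaf of free $\Lambda$-modules, compatible with reduction modulo $\ell$, with stalks
\[
\cW_a=H^1(U_{\bar k},\cF\otimes\cL_a).
\]
Let $\cV$ be the saturation of $\FT(j_*\cF)|_{\Gm}$ in $\cW$. It is pure of weight $0$ and has even rank $2m\deg N$, while $\cW/\cV$ has weight $2$. For $a\in k_n^\times$, let $\Omega_a$ be the character of the Galois group of $k_n(z)$ given by $\cL_a$. The order of vanishing of $L(E'/k_n(z),\Omega_a,s)$ at $s=1$ is the multiplicity of the eigenvalue $1$ of Frobenius on $\cV_a$.

Since $E_0(k)/\ell=H^1(k,E_0[\ell])$ is the module of Frobenius coinvariants of $E_0[\ell]$, we may view $\chi$ as a Galois-invariant linear form on $E_0[\ell]$. Let $\bar\cF_\chi\subset\bar\cF$ be the subsheaf of sections whose value at $z=1$ is killed by $\chi$. Put $\cE=\FT(Rj_*\bar\cF_\chi)|_{\Gm}$. We obtain an exact sequence of lisse sheaves over $k$:
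\begin{equation}\label{ext}
0\to\cL_1\to\cE\to\bar\cW\to0 .
\end{equation}
Finally, put $\cG=\FT(j_*\bar\cF)|_{\Gm}$. We view all these sheaves as representations of $\Pi^{\mathrm{ar}}=\pi_1(\mathbb G_{m,k})$ and of its geometric subgroup $\Pi$. Both $\cG$ and $\cV\otimes\Q$ are absolutely irreducible under $\Pi$, by Theorem~\ref{FT}(a). They are self-dual because $G$ is even.

\begin{lemma}\label{socle}
As representations of $\Pi$:
\begin{enumerate}
\item[(a)] The composition factors of $\bar\cV$ are $\cG$, once, and characters $\cL_z$ with $z$ a bad point. The multiplicity of $\cL_z$ is the difference of the conductor exponents of $\cF\otimes\Q$ and $\bar\cF$ at $z$.
\item[(b)] $\cG$ is the only simple subrepresentation of $\bar\cW$, and \eqref{ext} does not split over $\cG$.
\end{enumerate}
\end{lemma}
\begin{proof}
The injection $(j_*\cF)/\ell\to j_*\bar\cF$ has punctual cokernel with the stated dimensions. Composition factors do not depend on the lattice, so (a) follows.

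The perverse sheaf $Rj_*\bar\cF$ has no punctual subobject and is simple on $U$. So $j_*\bar\cF$ is its only simple subobject. The proper inclusion of sheaves $j_*\bar\cF_\chi\to j_*\bar\cF$ has no section. None of these sheaves has a constant constituent, so (b) follows from Theorem~\ref{FT}(a).
\end{proof}

\begin{lemma}\label{det}
$\Pi^{\mathrm{ar}}$ acts orthogonally on $\cV\otimes\Q$, and $\det\gamma=(-1)^{\deg\gamma}$.
\end{lemma}
\begin{proof}
Put $x=z^2$. Then $E'$ comes from a curve $E''/k(x)$ with conductor $N''=N(x^m-x)$, and $s(N'')=-1$. Let $a\in k_n^\times$. The involution $z\mapsto-z$ inverts $\Omega_a$, so the representation $\rho$ induced to $k_n(x)$ is dihedral. It is ramified only at $0$ and $\infty$, where $E''$ is good. Its determinant is the quadratic character $\eta$ of $k_n(z)/k_n(x)$.

The formula for unramified twists of local constants \cite[(5.5)]{Del} gives the local root numbers of $E''\otimes\rho$. They are $\eta(v)^{\operatorname{ord}_vN''}$ for $v\ne0,\infty$, and $\eta_v(-1)$ for $v=0,\infty$. The last two have product $1$ by reciprocity. So the global root number is $s(N'')^n=(-1)^n$. As $\cV$ has even rank, this is the determinant of Frobenius on $\cV_a$. Chebotarev's theorem gives the formula for all $\gamma$.

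Poincar\'e duality and $z\mapsto -z$ give a $\Pi^{\mathrm{ar}}$-invariant perfect pairing on $\cV\otimes\Q$. By irreducibility it is symmetric or alternating. The second is impossible because the determinant is nontrivial.
\end{proof}

\begin{lemma}\label{big}
The Zariski closure of $\Pi$ on $\cV\otimes\bar\Q_\ell$ is the special orthogonal group. The image $\Gamma$ of $\Pi$ on $\cG$ has no quotient of order $p$.
\end{lemma}
\begin{proof}
Let $V$ be $\cV\otimes\bar\Q_\ell$ or $\cG\otimes\bar\FF_\ell$. Write $V=\FT(\cA)$, and let $S$ be the ramification set of $\cA$. The dimension $d$ of $V$ is the degree of the conductor of $\cA$, so $d\geq\#S>16$. By Lemma~\ref{det}, it is enough to check the hypotheses of Proposition~\ref{groups}.

\step{Step 1: Local Monodromy}
Theorem~\ref{FT}(b) and Lemma~\ref{socle}(a) show that $V$ is tame at $0$, with $(u-1)^2=0$. Since $\FT(\cA)$ is a middle extension, the fixed space of $u$ is its stalk $H^1_c(\A^1_{\bar k},\cA)$, which has dimension $d-2$. So $\rk(u-1)=2$.

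Let $I$ be the inertia group at $\infty$. By the same two results, all slopes of $V$ are at most $1$, and the upper ramification group $I^1$ acts through a finite elementary abelian $p$-group $A$. The group $A$ is central in the image of $I$. The characters of $A$ occurring in $V$ are exactly the $\cL_z$ with $z\in S$. Note that $z\mapsto\cL_z|_{I^1}$ is an injective homomorphism.

\step{Step 2: Covers of $\Gm$}
Consider a connected \'etale cover of $\mathbb G_{m,\bar k}$ of degree $e$, tame at $0$ and with slopes at most $1$ at $\infty$. Let $n_0$ and $n_\infty$ be the numbers of points over $0$ and $\infty$. Let $\mathrm{Sw}$ be the Swan conductor at $\infty$ of the permutation representation. The Euler characteristic of the cover is $-\mathrm{Sw}$, so
\begin{equation}\label{euler}
n_0+n_\infty-2\le\mathrm{Sw}\le e-n_\infty .
\end{equation}
If $n_0=e$, this forces $n_\infty=1$ and $\mathrm{Sw}=e-1$. Then $e-1$ slopes equal $1$, so $I^1$ is transitive on the fibre.

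\step{Step 3: Primitivity}
Suppose $\Pi$ transitively permutes $e\geq2$ summands of $V$, each of dimension $r$. Step 2 applies to the corresponding cover. If $n_0=e$, then $V|_A$ is induced from a proper subgroup. So $S$ is stable under a nonzero translation, against Lemma~\ref{cosets}.

Suppose $n_0<e$. The fixed space of $u$ has dimension at most $rn_0$, so $r(e-n_0)\le2$. With \eqref{euler} this gives $rn_\infty\le2$. Since $A$ is central in the image of $I$, the summands in one $I$-orbit have the same stabilizer in $A$. This stabilizer acts on each of them by the same $r$ characters. So each of the $n_\infty$ orbits contributes at most $r$ cosets to $S$. Again this contradicts Lemma~\ref{cosets}.

\step{Step 4: Tensor Indecomposability}
Suppose $V=V_1\otimes V_2$ as projective representations, with $2\le\dim V_2\le\dim V_1$. Write $u=u_1\otimes u_2$ with $u_1,u_2$ unipotent. Then $2\geq\dim V_1\cdot\rk(u_2-1)$, so $u_2=1$ and $\dim V_2=2$. Step 2, applied to the finite quotients of the image of $\Pi$ in $\mathrm{PGL}(V_2)$, shows that this image is a quotient of $A$. An abelian subgroup of $\mathrm{PGL}_2$ of odd order fixes a line. So $V$ is reducible, a contradiction.
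\end{proof}

The next lemma lets us change the value at $E_0$ without changing the action on $\cV$. Its use of a central element is the standard device of Kummer theory, as in \cite{Rib}.

\begin{lemma}\label{unip}
Let $\Pi_0$ be the kernel of $\Pi$ on $\cV\oplus\cL_1$. If $\tilde v\in\cE$ lifts a nonzero element of $\bar\cV\subset\bar\cW$, then $\Pi_0$ does not fix $\tilde v$.
\end{lemma}
\begin{proof}
The elements of $\bar\cV$ whose lifts are fixed by $\Pi_0$ form a subrepresentation. Suppose it is nonzero. By Lemma~\ref{socle}(b) it contains $\cG$, so $\Pi_0$ acts trivially on the preimage $\cE_0$ of $\cG$ in $\cE$.

Let $\Pi_1\supset\Pi_0$ be the kernel of $\Pi$ on $\cG\oplus\cL_1$. It acts on $\cE_0$ through a $\Pi$-equivariant homomorphism
\[
c:\Pi_1/\Pi_0\to\operatorname{Hom}(\cG,\cL_1).
\]
By Lemma~\ref{big}, some $\delta\in\Pi$ acts trivially on $\cG$ and nontrivially on $\cL_1$. It is central in $\Pi/\Pi_1$. If $c$ were zero, the eigenspaces of $\delta$ would split $\cE_0$. So $c\ne0$.

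The group $\Pi_1/\Pi_0$ acts faithfully on $\cV$, and acts on the semisimplification of $\bar\cV$ through a $p$-group. The kernel of the latter action is a pro-$\ell$ group with the same image under $c$. It has a $\Pi$-stable filtration whose quotients are $\FF_\ell[\Pi]$-subquotients of $\operatorname{End}(\bar\cV)$. Hence the simple module $\operatorname{Hom}(\cG,\cL_1)$ is $\mathrm{Gal}(\FF/\FF_\ell)$-conjugate to a composition factor of $\operatorname{End}(\bar\cV)$.

This factor has dimension greater than one. By Lemma~\ref{socle}(a), it occurs in $\cG\otimes\cG$, or equals $\cG\otimes\cL_{\pm z}$ for a bad point $z$. Restricting to the kernel of $\Pi\to\Gamma$, we find that $\cL_{1-iz}$ factors through $\Gamma$ for some $i\in\FF_p$ and some bad point $z$. By Lemma~\ref{big}, $iz=1$. But no point of $\FF_p$ is bad.
\end{proof}

\subsection{Finishing the Proof of Theorem \ref{B}}

\begin{proof}[Proof of Proposition \ref{key}]
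We keep the notation above.

\step{Step 1: Choosing the Twist}
Consider the elements $\gamma\in\Pi^{\mathrm{ar}}$ with the following properties.
\begin{enumerate}
\item[(i)] $\gamma$ has odd degree and acts trivially on $\cL_1$.
\item[(ii)] $1$ is a simple root of the characteristic polynomial of $\gamma$ on $\cV$.
\item[(iii)] If $v$ generates $\cV^\gamma$, then $\bar v$ has no $\gamma$-fixed lift to $\cE$.
\end{enumerate}
Elements satisfying (i) exist, since $\cL_1$ is geometrically nontrivial. By Lemmas~\ref{det} and~\ref{big}, their images are Zariski dense in $\mathrm O\smallsetminus\mathrm{SO}$. In even dimension, every element of this component has the eigenvalue $1$, and a general element has it with multiplicity one. So some $\gamma$ satisfies (i) and (ii). If (iii) fails, then $\gamma$ fixes every lift of $\bar v$. We then replace $\gamma$ by $\gamma\tau$, where $\tau\in\Pi_0$ moves such a lift (Lemma~\ref{unip}).

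The three properties thus define a nonempty subset of $\Pi^{\mathrm{ar}}$. It is stable under conjugation. It is open, because the fixed line varies continuously with $\gamma$. By Chebotarev's theorem it contains the Frobenius element $\mathrm{Fr}$ of a point $a\in k_n^\times$.

\step{Step 2: A Point over the Extension}
By (i), $\Tr_{k_n/\FF_p}(a)=0$. So the extension of $k_n(z)$ cut out by $\Omega_a$ is $k_n(y)$, where
\[
y^p-y=a(z-1).
\]
Put $M=E'(k_n(y))$. The character $\Omega_a$ has odd order and is inverted by $z\mapsto-z$, so it is trivial on the ideles of $k_n(z^2)$. By (ii) and Theorem~\ref{GZ}, it occurs in $M\otimes\mathbb C$. Since $M\otimes\Q$ is a rational representation, all its nontrivial powers occur too.

Let $U'$ be the preimage of $U_{k_n}$ in the $y$-line. The Kummer map $M\otimes\Lambda\to H^1(U',\cF)$ is injective with torsion-free cokernel. One isotypic summand of the target is
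\[
H^1(U_{k_n},\cF\otimes\cL_a)=\cW_a^{\mathrm{Fr}}=\cV_a^{\mathrm{Fr}}=\Lambda v .
\]
The corresponding summand of $M\otimes\Lambda$ is nonzero, so it contains $v$.

Let $M^0\subset M$ be the subgroup of points that vanish at $y=\infty$, and let $\theta$ be the automorphism $y\mapsto y+1$. Then $(\theta-1)M\subset M^0$, and $\theta-1$ multiplies $v$ by a unit of $\Lambda$. Hence $v\in M^0\otimes\Lambda$.

\step{Step 3: Its Value at $y=0$}
The definition of $\bar\cF_\chi$ gives an exact sequence
\[
\cE_a^{\mathrm{Fr}}=H^1(U_{k_n},\bar\cF_\chi\otimes\cL_a)\to H^1(U_{k_n},\bar\cF\otimes\cL_a)\to H^1(k_n,\FF).
\]
The last map is restriction to $z=1$ followed by $\chi$, where the point $y=0$ trivializes $\cL_a$. By (iii), it does not kill $\bar v$. So for some $\sigma_1\in M^0$, the Kummer class of $\sigma_1(0)\in E_0(k_n)$ has nonzero image in $H^1(k_n,\FF_\ell)$. Corestriction $H^1(k_n,\FF_\ell)\to H^1(k,\FF_\ell)$ is an isomorphism, and corresponds to the trace on points. Therefore
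\[
\chi\bigl(\Tr_{k_n/k}\sigma_1(0)\bigr)\ne0 .
\]

\step{Step 4: Returning to $k$}
Write $q^n=p^\nu$, and set
\[
z=1+w^{q^n}-w,\qquad y=\sum_{i=0}^{\nu-1}(aw)^{p^i}.
\]
Then $y^p-y=a(z-1)$, so $k_n(y)\subset k_n(w)$. The points $w=0,\infty$ lie over $y=0,\infty$. Although $y$ depends on $a$, the polynomial $f(w)=G(1+w^{q^n}-w)$ has coefficients in $k$. We may therefore form
\[
\sigma=\Tr_{k_n(w)/k(w)}\sigma_1\in(f^*E)(k(w)).
\]
We have $f(0)=0$, $\sigma(\infty)=O$ and $\chi(\sigma(0))\ne0$. Finally, $E$ has an odd place because $s(N)=-1$, and $f$ is \'etale over it. So $f^*E$ has an odd place.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Consider the nonconstant $f\in k[w]$ such that $f(0)=0$ and $f^*E$ has an odd place. Choose one for which the subgroup
\[
H(f)=\{\sigma(0):\sigma\in(f^*E)(k(w)),\ \sigma(\infty)=O\}\subset E_0(k)
\]
is maximal. If $P\notin H(f)$, then some prime $\ell$ dividing the order of $P$ divides the index of $H(f)$. Take a nonzero $\chi:E_0(k)\to\FF_\ell$ that kills $H(f)$. Proposition~\ref{key}, applied to $f^*E$, gives a polynomial $g$ such that $\chi$ is nonzero on $H(f\circ g)$. Since $g$ fixes $0$ and $\infty$, this group contains $H(f)$. This contradicts maximality.
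\end{proof}

\section{Disclosure of Artificial Intelligence (AI) Use}

The arguments and text of this paper were produced by an AI system and have not been refereed. No proof relies on a computer calculation.

\end{document}
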